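\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\p}{\mathfrak p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bk}{\mathbf k}
\newcommand{\bw}{\mathbf w}
\newcommand{\eps}{\varepsilon}
\newcommand{\st}{\mathsf t}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
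\newcommand{\sz}{\mathsf z}
\newcommand{\bQp}{\overline{\Q}_p}
\newcommand{\smatr}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Valuations of anticyclotomic $L$-values]{Valuations of anticyclotomic $L$-values of Hilbert modular forms: the case of arbitrary degree and slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a Hilbert eigenform of parallel weight two and trivial character over a totally real field $F$, let $E/F$ be a CM extension, and let $\p\mid p$ be a prime of $F$ of local degree $d$. We study the central $L$-values of $\pi$ in the anticyclotomic $\Z_p^d$-extension of $E$ attached to $\p$, assuming that the root number is $+1$ and that $\pi$ does not have CM by $E$. We construct a non-zero analytic $L$-function of $d$ variables in characteristic $p$, and deduce that the $p$-adic valuations of the central values obey an Iwasawa formula with periodic coefficients along every $\Z_p$-extension outside finitely many hyperplanes. No condition is imposed on $p$, on $F_\p$, on $\pi_\p$ or on the residual Galois representation.
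\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

When the twists of an $L$-value along a $\Z_p$-extension are interpolated by a non-zero bounded measure, their valuations at the characters of order $p^n$ are of the form $\mu+\lambda/p^n$ for $n$ large. For the anticyclotomic twists of an ordinary modular form, such a measure was constructed by Bertolini and Darmon \cite{BD}, and Vatsal \cite{Vat} determined its $\mu$-invariant. This theory extends to ordinary Hilbert modular forms (\cite{CV2}, \cite{VO}, \cite{Hung}). For a non-ordinary form the construction does not give a bounded measure, and the valuations are harder to control.

Over $\Q$, at a prime of good supersingular reduction, the work of Kurihara \cite{Kur}, Perrin-Riou \cite{PR} and Pollack \cite{Pol} gives a formula depending on the parity of $n$; see \cite{DI}, \cite{PW}, \cite{ARK} for the anticyclotomic tower. There are also results at additive primes (\cite{LPP}, \cite{BKNO}), and Rodrigues Jacinto \cite{RJ} constructs cyclotomic $p$-adic $L$-functions in infinite slope near the boundary of weight space. In all these works the local field is $\Q_p$. At a prime $\p$ of local degree $d\geq2$ of a totally real field, the anticyclotomic tower has $d$ variables and no formula seems to be known in the non-ordinary case. Already when $a_\p=0$ the natural distribution has order $d/2\geq1$, so it is not determined by its values at characters of finite order.

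We treat here a prime of any degree and a form of any slope. Let $F$ be a totally real field, $\p\mid p$ a prime of $F$ and $d=[F_\p:\Q_p]$. Let $\pi$ be a cuspidal automorphic representation of $\PGL_2(\A_F)$ of parallel weight two. Let $E/F$ be a CM extension with quadratic character $\eta$, and $T$ the torus $E^\times/F^\times$ over $F$. If $U$ denotes the maximal compact subgroup of $T(\A_{F,f}^\p)$, then
\[\cG:=T(F)\backslash T(\A_{F,f})/U\]
is the product of $\Z_p^d$ and a finite group. Let $\cX\subset\Hom(\cG,\Q_p)\cong\Q_p^d$ be the set of continuous surjections $\cG\to\Z_p$. Each $X\in\cX$ cuts out an anticyclotomic $\Z_p$-extension of $E$. Fix a character $\chi_0$ of $T(F)\backslash T(\A_{F,f})$ of finite order, and put
\[\chi_{X,n}:=\chi_0\cdot\zeta_{p^n}^{X}.\]
For $n$ large, the root number of $L(s,\pi_E\otimes\chi_{X,n})$ is independent of $X$ and $n$; we call it the generic root number. By Waldspurger's formula \cite{Wal} there is a period $\Omega\in\mathbb C^\times$ such that, for $\chi=\chi_{X,n}$ with $n$ large,
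\[L^{\rm alg}(\chi):=\mathrm N(\mathfrak f_\chi)\,L(\tfrac12,\pi_E\otimes\chi)/\Omega\]
is algebraic. Here $\mathfrak f_\chi\subset\cO_F$ is the conductor of $\chi$ as a ring class character. We fix any such $\Omega$, and write $v$ for the $p$-adic valuation.

\begin{theorem}\label{thm-main}
Suppose that $\pi\not\cong\pi\otimes\eta$ and that the generic root number is $+1$. There exist an integer $N\geq1$, rational numbers $\mu^+,\mu^-$ and finitely many linear hyperplanes of $\Hom(\cG,\Q_p)$ with the following property. If $X\in\cX$ lies on none of these hyperplanes, then for all large $n$
\[v\bigl(L^{\rm alg}(\chi_{X,n})\bigr)=\mu^{\delta(X,n)}+\frac{\lambda(X,n)}{p^n},\]
where the sign $\delta(X,n)$ and the rational number $\lambda(X,n)$ are locally constant in $X$ and depend on $n$ only modulo $N$. If $\p$ splits in $E$, then $\delta(X,n)=+$.
\end{theorem}

For $d=2$, the formula therefore holds along all but finitely many of these $\Z_p$-extensions. The prime $\p$ may be ramified or lie above $2$, and $\pi_\p$ may be supercuspidal.

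\begin{remark}
Finitely many exceptional hyperplanes appear in the ordinary theory as well, by Monsky's theorem \cite{Mon}: the $\mu$-invariant may jump along them. We prove no formula on the exceptional hyperplanes, and we do not compute $N$ or $\mu^\pm$.
\end{remark}

The bounded measure is replaced by an analytic function in characteristic $p$. We show that the normalised toric periods converge, in the field of norms of the cyclotomic tower, to the values of a non-zero analytic function of $d$ variables (Theorem \ref{thm-L}). This function lives on the boundary of the space of characters of $\cG$, in the sense familiar from \cite{AIP}. The role of a $U_\p$-eigenvector is played by a sequence of vectors $w_m$, each obtained from the previous one by a twisted trace. The main point is that these traces lose only a bounded power of $p$ in total (Proposition \ref{prop-size}). This is a substitute for the \'etaleness of the $(\varphi,\Gamma)$-modules of \cite{Col} and \cite{BHHMS}.

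We deduce it from the existence of an infinitesimal character (\cite{DPS}, \cite{PQ}). The idea of extracting information modulo $p$ from the symbols of Casimir elements is due to Sorgdrager \cite{Sor}. Our Lemma \ref{lem-lift} is a variant of one of his results, for a filtration centred at a character of the unipotent group. The non-vanishing rests on the equidistribution theorem of Cornut and Vatsal \cite{CV1}.

Section 2 is local. It contains the estimates on the vectors $w_m$, their limit in characteristic $p$ (Theorem \ref{thm-limit}), and a lemma on zeros of analytic functions. In Section 3 we construct the $L$-function and prove Theorem \ref{thm-main}.

We fix embeddings of $\overline\Q$ in $\mathbb C$ and in $\bQp$, normalise $v(p)=1$, and choose a compatible system $(\zeta_{p^n})_n$ of primitive $p^n$-th roots of unity. We put $\theta_n:=p^{1-n}/(p-1)$, so that $v(\zeta_{p^n}-1)=\theta_n$ for $n\geq1$. The coefficient field is a finite extension $L$ of $\Q_p$, and $L_n:=L(\zeta_{p^n})$. The valuation of a function is the infimum of the valuations of its values.

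\section{Local input}

Let $K$ be an extension of $\Q_p$ of degree $d$, with ring of integers $\cO$, and let $G=\PGL_2(K)$. We write
\[u(x)=\smatr1x01,\qquad \bar u(x)=\smatr10x1,\qquad a(y)=\smatr y001,\]
and $H_l$ for the image of $1+p^lM_2(\cO)$ in $G$. Choose a generator $\ell$ of the $\cO$-module $\Hom_{\Z_p}(\cO,\Z_p)$, and a $\Z_p$-basis $\beta_1,\dots,\beta_d$ of $\cO$ with $\ell(\beta_1)=1$ and $\ell(\beta_i)=0$ for $i>1$. Let $\psi$ be the character of $K$ given by $\psi(x/p^n)=\zeta_{p^n}^{\ell(x)}$ for $x\in\cO$; its conductor is $\cO$. Let $\cS\ni0$ be a set of representatives of $\cO/p$.

Let $\mathfrak g$ be the Lie algebra of $G$ over $\Q_p$. Then $\mathfrak g\otimes\bQp$ is a sum of copies of $\mathfrak{pgl}_2$ indexed by the embeddings $\sigma:K\to\bQp$. Let $e_\sigma,h_\sigma,f_\sigma$ be the elements $\smatr0100,\smatr1000,\smatr0010$ of the $\sigma$-th copy, and let
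\[\mathcal C_\sigma=h_\sigma^2+h_\sigma+f_\sigma e_\sigma\]
be its Casimir element.

Let $\cY$ be a profinite set with a continuous right action of $G$, on which $H_l$ acts freely with finitely many orbits for $l$ large. Let $\Pi\subset C(\cY,\Q_p)$ be a closed $G$-stable subspace. We work under the following assumption.

\medskip
\noindent{\bf Assumption C.} Each $\mathcal C_\sigma$ kills $\Pi^{\rm la}\otimes\bQp$, where $\Pi^{\rm la}$ is the space of locally $\Q_p$-analytic vectors.
\medskip

We fix $\varphi\in\Pi\otimes L$, invariant under $u(\cO)$ and under $H_{l_0}$ for some $l_0\geq1$.

\begin{definition}
For $m\geq0$ put
\[\varphi_m=\sum_{x\in p^{-m}\cO/\cO}\psi(-x)u(x)\varphi,\qquad w_m=a(p^m)\varphi_m\ \in\Pi\otimes L_m.\]
\end{definition}

We assume throughout this section that $\varphi_m\neq0$ for all $m$. Directly from the definition,
\begin{equation}\label{eq-rec}
u(x)w_m=\psi(x/p^m)w_m\quad(x\in\cO),\qquad
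w_{m+1}=\sum_{x\in\cS}\psi(-x/p^{m+1})u(x)a(p)w_m.
\end{equation}
The vector $w_m$ is a combination of $u(\cO)$-translates of $a(p^m)\varphi$, so it is fixed by $H_{m+l_0}$. If $m\geq l_0$ it is also fixed by $a(1+p^m\cO)$, since this group fixes every term of the sum defining $\varphi_m$.

\subsection{A filtration on the Iwasawa algebra}

Let $e_i,h_i,f_i\in\mathfrak g$ be the matrices $\smatr0{\beta_i}00,\smatr{\beta_i}000,\smatr00{\beta_i}0$. Let $J\subset U(\mathfrak g)$ be the set of elements which lie, over $\bQp$, in the ideal generated by the $\mathcal C_\sigma$.

\begin{lemma}\label{lem-casimir}
For each $i$, the ideal $J$ contains elements of the form
\begin{enumerate}
\item[(a)] $h_i^{d+1}+P+\sum_{j,l}P_{jl}f_je_l$,
\item[(b)] $f_ie_1+P'+\sum_j\sum_{l\geq2}c_{jl}f_je_l$,
\end{enumerate}
where $c_{jl}\in\Q_p$, and $P,P_{jl},P'\in\Q_p[h_1,\dots,h_d]$ have degrees at most $d$, $d-1$, $2$ respectively.
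\end{lemma}

\begin{proof}
Every monomial of degree $d+1$ in the $d$ elements $h_\sigma$ is divisible by a square. Thus $h_i^{d+1}=\sum_\sigma Q_\sigma h_\sigma^2$ with $\deg Q_\sigma\leq d-1$, and the average of the Galois conjugates of $\sum_\sigma Q_\sigma\mathcal C_\sigma$ has the form (a). If $(\beta_l^*)$ is the dual basis for the trace form, then $e_\sigma=\sum_l\sigma(\beta_l^*)e_l$. Hence $\sum_\sigma\sigma(\beta_i/\beta_1^*)\mathcal C_\sigma$ has the form (b).
\end{proof}

Choose $r_0\geq0$ such that all the coefficients in Lemma \ref{lem-casimir} have valuation at least $-r_0$, and an integer $r>\max(r_0+1,l_0)$. Put
\[\omega=\tfrac23,\qquad\omega_-=p^{-r}\omega,\qquad\omega_+=p^{2r}\omega.\]
What we use about $\omega$ is that $1/p<\omega<1$. Choose $c\geq2$ such that $p^c\omega_->2\omega_+$ and $H:=H_c$ acts freely on $\cY$. In the ring $R=\Z_p[[\st]][[H]]$, where $\st$ is a central variable, set
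\[\sx_i=\bar u(p^c\beta_i)-1,\qquad\sy_i=a(\exp(p^c\beta_i))-1,\qquad\sz_i=u(p^c\beta_i)-(1+\st)^{\ell(\beta_i)}.\]
By the Iwahori decomposition, every element of $R$ is uniquely a series in the ordered monomials $\st^n\sx^{\mathbf i}\sy^{\mathbf j}\sz^{\mathbf l}$ with coefficients in $\Z_p$. Given an integer $D>2\omega_+$, we assign to $p,\st,\sx_i,\sy_i,\sz_i$ the weights $D,1,\omega_-,\omega,\omega_+$. The weight $\wt(q)$ of $q\in R$ is the least weight of a term of its expansion.

\begin{lemma}
The weight defines a ring filtration on $R$, and $\gr R$ is the commutative polynomial ring $S[\bar p]$, where $S=\F_p[\st,\sx_i,\sy_i,\sz_i]$ and $\bar p$ is the symbol of $p$.
\end{lemma}

\begin{proof}
A commutator in $H$ lies in $H_{2c}$, so it is a $p^c$-th power in $H$. The additive commutator of two variables therefore lies in $pR+\mathfrak m^{p^c}$, where $\mathfrak m$ is the maximal ideal. It is thus a convergent sum of words in $p$ and the variables, each of total weight greater than $2\omega_+$. So any word can be reordered modulo words of larger weight. Iterating, a word of weight $s$ equals the corresponding ordered term plus a series of weight greater than $s$. Both assertions follow.
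\end{proof}

Let $o_1,\dots,o_\nu$ represent the $H$-orbits in $\cY$, and put
\[I_0=\Bigl\{(q_j)\in\Z_p[[H]]^\nu:\ \sum_j(q_jf)(o_j)=0\text{ for all }f\in\Pi\Bigr\}.\]
This is a right submodule. The quotient $M=\Z_p[[H]]^\nu/I_0$ has no $p$-torsion, and $M[1/p]$ is the dual of $\Pi$. Let $I=I_0R\subset R^\nu$, so that $R^\nu/I=M[[\st]]$. Let $\bar I$ be the image of $I$ in $(R/p)^\nu$, and put $\cI=\gr\bar I\subset S^\nu$. Note that $\cI$ does not depend on $D$. We write $\mathbf 1_j$ for the standard basis vectors.

If $\tau$ is a root of an Eisenstein polynomial of degree $D$ over $\Z_p$, then $\st\mapsto\tau$ makes $R_\tau=\Z_p[\tau][[H]]$ a filtered quotient of $R$, in which a scalar $\alpha$ has weight $Dv(\alpha)$. Let $I_\tau$ be the image of $I$ in $R_\tau^\nu$.

\begin{lemma}\label{lem-lift}
If $D$ is large enough, then $\gr R_\tau=S$ and $\gr I_\tau=\cI$ for every such $\tau$.
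\end{lemma}

\begin{proof}
Choose finitely many elements of $\bar I$ whose symbols generate $\cI$, and lift them to $I$. If $D$ exceeds their weights, the lifts have the same symbols, so $\gr I\supset\cI[\bar p]$.

Let $\mathfrak B$ be a set of monomials which gives an $\F_p$-basis of $S^\nu/\cI$. Suppose that some element of $I$ has its symbol outside $\cI[\bar p]$. Subtracting elements of $I$ one weight at a time, we obtain a non-zero convergent $\Z_p$-combination of $\mathfrak B$ lying in $I$. As $R^\nu/I$ has no $p$-torsion, we may assume that this combination is non-zero modulo $p$. The symbol of its reduction is then a non-zero combination of $\mathfrak B$ lying in $\cI$, which is absurd.

Hence $\gr(R^\nu/I)=(S^\nu/\cI)[\bar p]$. The symbol of the Eisenstein polynomial is $\st^D+\alpha\bar p$ with $\alpha\in\F_p^\times$. It is not a zero divisor on this module or on $S[\bar p]$, so passing to the quotient by the polynomial commutes with $\gr$.
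\end{proof}

\begin{proposition}\label{prop-nilp}
The elements $\sx_i$ and $\sy_i$ act nilpotently on $(S^\nu/\cI)[1/\st]$.
\end{proposition}

\begin{proof}
Take $D$ large and $\tau$ as above. The function $\wt/D$ extends to a valuation on $R_\tau[1/p]$, which we denote by $v$. Let $\mathcal D$ be the completion; its graded ring is $S[1/\st]$. Since $v(g-1)\geq\omega_-/D$ for $g\in H$, the distribution algebra $D(H,\Q_p)$ maps continuously to $\mathcal D$.

The dual of $\Pi^{\rm la}$ is $M\otimes_{\Z_p[[H]]}D(H,\Q_p)$ by \cite[Thm. 7.1]{ST}. Assumption C therefore gives $\mathbf 1_jq\in I_\tau\mathcal D$ for all $q\in J$. An element of $I_\tau\mathcal D$ is a limit of elements of $I_\tau[1/p]$, so its symbol lies in $\cI[1/\st]$ by Lemma \ref{lem-lift}. Thus the symbol of any $q\in J$ kills $(S^\nu/\cI)[1/\st]$.

Put $\Lambda(s)=\min_{j\geq0}(p^js-j)$ for $s>0$. This function is increasing, and $\Lambda(ps)=\Lambda(s)+1$ for $s$ small. If $v(q)=s$, then $v(\log(1+q))\geq\Lambda(s)$. If moreover $s$ is not one of the $\theta_j$, a single term of the logarithm dominates. In that case equality holds, and the symbol of $\log(1+q)$ is a unit times a power of the symbol of $q$.

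Set $\kappa=\Lambda(\omega/D)-c$, which is less than $-r_0$ for $D$ large. We have $f_i=p^{-c}\log(1+\sx_i)$ and $h_i=p^{-c}\log(1+\sy_i)$. In both cases below, neither $\omega/D$ nor $\omega_-/D$ is one of the $\theta_j$, so
\[v(f_i)=\kappa-r,\qquad v(h_i)=\kappa,\qquad v\bigl(e_i-p^{-c}\ell(\beta_i)\log(1+\tau)\bigr)\geq\kappa+2r.\]

First take $\tau=\zeta_{p^n}-1$ with $n$ large, so that $\log(1+\tau)=0$. In Lemma \ref{lem-casimir}(a) the first term has valuation $(d+1)\kappa$. The other two have valuations at least $d\kappa-r_0$ and $(d+1)\kappa+r-r_0$, which are larger. The symbol of this element is thus a unit times a power of $\sy_i$.

Next take $\tau=p^{1/D}$ with $D$ a large prime. Then $p^{-c}\log(1+\tau)$ has valuation $\Lambda(1/D)-c\leq\kappa+1$. So $v(e_1)\leq\kappa+1$ and the symbol of $e_1$ is a unit. In Lemma \ref{lem-casimir}(b) the first term has valuation at most $2\kappa-r+1$, and the others at least $2\kappa-r_0$. The symbol of this element is thus a unit times a power of $\sx_i$.
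\end{proof}

\subsection{The size of $w_m$}

For $m>c$ put $\tau_m=\zeta_{p^{m-c}}-1$, of degree $D=1/\theta_{m-c}$. The ring $R_{\tau_m}$ acts on $\Pi\otimes L_m$, and $\sz_iw_m=0$ by \eqref{eq-rec}.

\begin{proposition}\label{prop-estimate}
There is a constant $C_0$ such that, for all large $m$ and all $q\in R_{\tau_m}$,
\[v(qw_m)\geq v(w_m)+(\wt(q)-C_0)\theta_{m-c}.\]
\end{proposition}

\begin{proof}
By Proposition \ref{prop-nilp} we can choose $C_0$ such that every monomial of degree at least $C_0$ in the $\sx_i,\sy_i$ kills $(S^\nu/\cI)[1/\st]$. Write $\tau=\tau_m$ and $\theta=\theta_{m-c}$. The linear form
\[\Phi:R_\tau^\nu\to L_m,\qquad (q_j)\mapsto\sum_j(q_jw_m)(o_j)\]
kills $I_\tau$ and every ordered monomial involving some $\sz_i$. Let $\epsilon$ be the infimum of $v(\Phi(\mathsf m))-\theta\wt(\mathsf m)$ over the monomials $\mathsf m=\mathbf 1_j\sx^{\mathbf i}\sy^{\mathbf j}$.

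This infimum is attained. Indeed, $(1+\sy_i)^{p^{m-c}}$ fixes $w_m$, and $(1+\sx_i)^{p^{m+l_0-c}}$ acts trivially on the finite dimensional span of $Hw_m$. Diagonalising the $\sy_i$ and then the $\sx_i$, we find
\[v(\sx^{\mathbf i}\sy^{\mathbf j}w_m)\geq\theta\,(p^{-l_0}|\mathbf i|+|\mathbf j|)-O_m(1),\]
while $\omega_-<p^{-l_0}$ and $\omega<1$.

We have $v(\Phi(q))\geq\epsilon+\theta\wt(q)$ for all $q\in R_\tau^\nu$. Let $\mathsf m$ attain the infimum, and suppose that its degree is at least $C_0$. By Lemma \ref{lem-lift}, some $\tau^n\mathsf m$ is congruent modulo $I_\tau$ to an element of strictly larger weight. Applying $\Phi$ gives $v(\Phi(\mathsf m))>\epsilon+\theta\wt(\mathsf m)$, a contradiction. So $\wt(\mathsf m)\leq C_0$, and $\epsilon\geq v(w_m)-C_0\theta$. It remains to note that the value of $qw_m$ at $o_jg$, for $g\in H$, is $\Phi(\mathbf 1_jgq)$.
\end{proof}

\begin{corollary}\label{cor-level}
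For every $A>0$ there is an $l$ such that $v(gw_m-w_m)\geq v(w_m)+A\theta_m$ for all $m\geq0$ and $g\in H_l$.
\end{corollary}

\begin{proof}
An element $g\in H_{c+k}$ is a $p^k$-th power in $H$, so $\wt(g-1)\geq\min(D,p^k\omega_-)$. If $p^k\omega_-\geq A+C_0$, Proposition \ref{prop-estimate} gives the inequality for all large $m$. We then increase $l$ until $H_l$ fixes the remaining $w_m$.
\end{proof}

\begin{proposition}\label{prop-size}
There is an integer $C\geq1$ such that, for all $m\geq0$,
\[0\leq v(w_{m+1})-v(w_m)\leq C\theta_{m+1}.\]
In particular $0\leq v(w_n)-v(w_m)\leq C\theta_m$ whenever $n\geq m$.
\end{proposition}

\begin{proof}
The lower bound is clear from \eqref{eq-rec}. For the upper bound we may assume $m$ large. We use the diagonal torus to isolate the term $x=0$ in
\[W:=a(p)^{-1}w_{m+1}=\sum_{x\in\cS}\psi(-x/p^{m+1})u(x/p)w_m.\]
Put $\theta=\theta_{m-c}$, and fix $k\geq d$ with $p^{k-1}(p\omega-1)>C_0$. For $z\in p^{c+k}\cO$ put $\gamma_z=a(\exp z)$ and $\psi_x(z)=\psi(zx/p^{m+1})$. By \eqref{eq-rec},
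\[\gamma_zu(x/p)w_m=\psi\bigl((1-\exp(-z))x/p^{m+1}\bigr)\,u(x/p)\gamma_zw_m.\]
Since $1-\exp(-z)\equiv z\pmod{p^{2c+2k-1}}$, the scalar on the right differs from $\psi_x(z)$ by an element of valuation at least $p^{2k}\theta$.

For $x\neq0$ the character $\psi_x$ has order exactly $p^{m+1-c-k}$. Thus $v(\psi_x(z)-1)\geq p^{k-1}\theta$ for all $z$, with equality for some $z=z_x$. Define
\[Q_{x'}=\prod_{x\in\cS\setminus\{0\}}\bigl(\psi_{x'}(z_x)\gamma_{z_x}-\psi_x(z_x)\bigr)\in R_{\tau_m}\qquad(x'\in\cS).\]
As $Q_{x'}$ is the twist of $Q_0$ by the character $\psi_{x'}$, the preceding paragraph gives
\[v\bigl(Q_0u(x'/p)w_m-u(x'/p)Q_{x'}w_m\bigr)\geq v(w_m)+p^{2k}\theta.\]

Put $C_1=(p^d-1)p^{k-1}$, which is less than $p^{2k}$. For $m$ large we have $\wt(\gamma_z-1)\geq p^k\omega$. Expanding the product, $Q_{x'}$ is the sum of the scalar $\prod_{x\neq0}(\psi_{x'}(z_x)-\psi_x(z_x))$ and of an element of weight at least
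\[C_1+p^{k-1}(p\omega-1)>C_1+C_0.\]
The scalar vanishes if $x'\neq0$, and has valuation $C_1\theta$ if $x'=0$. Proposition \ref{prop-estimate} now shows that $v(Q_0W)=v(w_m)+C_1\theta$. Since $v(w_{m+1})=v(W)\leq v(Q_0W)$, the upper bound follows. The last assertion is obtained by summing.
\end{proof}

\subsection{The limit in characteristic $p$}

We use the field of norms of $\bigcup_nL_n$ over $L$ in the following form (\cite[\S2, \S4]{Win}). There are a local field $\bk$ of characteristic $p$ with finite residue field, an element $\eps\in\bk$, a valuation $\val$ on $\bk$ with $\val(\eps-1)=1$, an integer $n_0$, and ring homomorphisms
\[\iota_n:\cO_{L_n}\to\cO_\bk/(\eps-1)^{p^{n-n_0}}\qquad(n\geq n_0)\]
with the following properties:
\begin{enumerate}
\item[--] $\iota_n(\zeta_{p^n})=\eps$, and $\iota_{n+1}(x)=\iota_n(x)^p$ for $x\in\cO_{L_n}$;
\item[--] $\val(\iota_n(x))=v(x)/\theta_n$ whenever one of the two sides is less than $p^{n-n_0}$.
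\end{enumerate}

\begin{definition}
Let $x_n\in L_n$, for $n$ in an infinite set of positive integers, and let $x\in\bk$. We write $x_n\rightsquigarrow x$ if, for some integer $j$, the elements $(\zeta_{p^n}-1)^jx_n$ are integral for $n$ large and their images under $\iota_n$ converge to $(\eps-1)^jx$.
\end{definition}

This notion is compatible with sums, with products, and with inverses when the limit is non-zero. If $x_n\rightsquigarrow x$, then $v(x_n)/\theta_n$ tends to $\val(x)$, and is eventually equal to it if $x\neq0$. The shifted sequence, whose $n$-th term is $x_{n-1}$, has limit $x^p$.

\begin{theorem}\label{thm-limit}
There exist an integer $N\geq1$ and elements $\rho_n\in L_n^\times$ such that, for $n$ large,
\[v(\rho_n)=v(w_n)=\mu_\varphi+\lambda_n/p^n,\]
where $\mu_\varphi,\lambda_n\in\Q$ and $\lambda_n$ depends only on $n$ modulo $N$, and such that the following holds. As $n\to\infty$ in a fixed class modulo $N$, there is a limit
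\[w_{n-k}(o)/\rho_n\rightsquigarrow\bw_k(o)\]
for all $k\geq0$ and $o\in\cY$. The functions $\bw_k:\cY\to\bk$ satisfy:
\begin{enumerate}
\item[(i)] $-Cp^k\leq\val(\bw_k)\leq0$;
\item[(ii)] $u(x)\bw_k=\eps^{p^k\ell(x)}\bw_k$ for $x\in\cO$, and $\bw_k=\sum_{x\in\cS}\eps^{-p^k\ell(x)}u(x)a(p)\bw_{k+1}$;
\item[(iii)] there is an $l$ such that $\val(g\bw_k-\bw_k)\geq2p^k$ for all $k\geq0$ and $g\in H_l$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $l$ be given by Corollary \ref{cor-level} for $A=C+2$, and fix an ordered list of representatives of the finite set $\cY/H_l$. The valuation of $w_m$ is attained at some point of the list. Let $\rho_m$ be the value of $w_m$ at the first such point, and put $W_m=\iota_m(w_m/\rho_m)$. Modulo $(\eps-1)^A$ the function $W_m$ is $H_l$-invariant, so it belongs to a finite set independent of $m$. Choose $m_1$ large and $N\geq1$ with $W_{m_1}\equiv W_{m_1+N}\pmod{(\eps-1)^A}$.

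By \eqref{eq-rec},
\[\iota_{m+1}(w_{m+1}/\rho_m)=\sum_{x\in\cS}\eps^{-\ell(x)}u(x)a(p)W_m^p,\]
and this function has valuation at most $C$ by Proposition \ref{prop-size}. Suppose that $W_m$ is known modulo $(\eps-1)^{A'}$, with $A'\geq A$. Then the right hand side is known modulo $(\eps-1)^{pA'}$. This determines the point at which $\rho_{m+1}$ is taken, the element $\iota_{m+1}(\rho_{m+1}/\rho_m)$ modulo $(\eps-1)^{pA'}$, and $W_{m+1}$ modulo $(\eps-1)^{pA'-C}$. The rule which does so is independent of $m$, and $pA'-C>A'$. By induction,
\[W_{m_1+j}\equiv W_{m_1+N+j}\pmod{(\eps-1)^{A+j}}\qquad(j\geq0).\]

Hence $w_m/\rho_m$ and $\rho_m/\rho_{m-1}$ have limits along each class modulo $N$, and the second limit is non-zero. Shifting and multiplying, we get the limits $\bw_k$. Moreover $(v(\rho_m)-v(\rho_{m-1}))/\theta_m$ is rational and eventually periodic, and summing geometric series gives the formula for $v(\rho_n)$.

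The lower bound in (i) follows from Proposition \ref{prop-size}. For the upper bound, evaluate at the point defining $\rho_{n-k}$, which is eventually constant in the class. Finally (ii) is the limit of \eqref{eq-rec}, and (iii) follows from Proposition \ref{prop-size} and the choice of $l$.
\end{proof}

\subsection{A lemma on zeros}

For $j\geq0$ let $\mathcal A_j$ be the algebra of analytic functions over $\bk$ on the closed polydisc $\val(Z_i)\geq p^j$, $1\leq i\leq d$. We write $\val$ for its Gauss valuation. For $y\in p^j\Z_p^d$, the point $\eps^y-1:=(\eps^{y_i}-1)_i$ lies in this polydisc.

\begin{lemma}\label{lem-zeros}
Let $\cL\in\mathcal A_j$ be non-zero. The set of $y\in p^j\Z_p^d$ with $\cL(\eps^y-1)=0$ is contained in a finite union of affine hyperplanes.
\end{lemma}

\begin{proof}
Write $\bk=\F((\varpi))$. Consider first a non-zero $\phi\in\F[[Z_1,\dots,Z_d]]$. In this case the statement goes back to Monsky \cite{Mon}, and it can be seen as follows. The equation $\phi(\eps^y-1)=0$ says that $\phi$ vanishes on the one-parameter subgroup of $\widehat{\mathbb G}_m^d$ defined by $y$. The Zariski closure of all these subgroups is stable under $\Z_p^\times$. By Chai's rigidity theorem \cite{Chai}, a reduced irreducible closed formal subscheme of $\widehat{\mathbb G}_m^d$ over $\overline\F_p$ which is stable under an open subgroup of $\Z_p^\times$ is a formal subtorus. So the closure is a finite union of subtori, which are proper as $\phi\neq0$. Hence the $y$ lie in finitely many hyperplanes.

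We reduce to this case. By compactness and translation, it suffices to consider $y$ near $0$. Write
\[\cL=\sum_{n\in\Z}\varpi^n\phi_n,\qquad\phi_n\in\F[[Z_1,\dots,Z_d]],\]
and let $\mathfrak n=(Z_1,\dots,Z_d)$. After scaling $\cL$, there is an $s>0$ with $\phi_n\in\mathfrak n^{\lceil s|n|\rceil}$ for all $n<0$. The ideal $\mathfrak a\neq0$ generated by all the $\phi_n$ is generated by those with $|n|\leq n_1$, for some $n_1$. By the Artin--Rees lemma, if $q$ is a large power of $p$, then
\[\phi_{n+iq}\in\mathfrak n^{|i|+1}\mathfrak a\qquad\text{for all }|n|\leq n_1\text{ and }i<0.\]

Let $y\in q\Z_p^d$ and $z=\eps^y-1$, and suppose that $\cL(z)=0$. The coordinates of $z$ lie in $\varpi^q\F[[\varpi^q]]$. Separating the exponents of $\varpi$ modulo $q$, we get for every $n$
\[\sum_{i\in\Z}\varpi^{iq}\phi_{n+iq}(z)=0.\]
If $\mathfrak a$ does not vanish at $z$, choose $|n|\leq n_1$ such that $\ord_\varpi\phi_n(z)$ is the least order of a value of $\mathfrak a$ at $z$. Then every term with $i\neq0$ has strictly larger order than the term with $i=0$, which is impossible. So $\mathfrak a$ vanishes at $z$, and the first paragraph applies.
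\end{proof}

\section{Global input}

We return to the notation and the hypotheses of Theorem \ref{thm-main}, and take $K=F_\p$. Write $\cG=\Delta\times\Gamma$ with $\Delta$ finite and $\Gamma\cong\Z_p^d$. We choose lifts to $T(\A_{F,f})$ of the elements of $\Delta$, lifting $1$ to $1$.

\begin{lemma}\label{lem-delta}
The group $T(\A_{F,f}^\p)/U$ is torsion free and embeds in $\cG$. In particular, the elements of $\Delta$ are pairwise distinct modulo $T(F)T(\A_{F,f}^\p)$.
\end{lemma}

\begin{proof}
The group is a direct sum of copies of $\Z$, one for each prime other than $\p$ which splits in $E$. It embeds because an element of $T(F)$ with trivial component at $\p$ is trivial.
\end{proof}

\subsection{The space of quaternionic forms}

Let $\mathfrak q\neq\p$ be a prime. By Tunnell and Saito (\cite{Tun}, \cite{Sai}), there is exactly one quaternion algebra over $F_{\mathfrak q}$ containing $E_{\mathfrak q}$ on which the transfer of $\pi_{\mathfrak q}$ has a non-zero $\chi_{0,\mathfrak q}^{-1}$-equivariant linear form. It does not change if $\chi_0$ is replaced by $\chi_{X,n}$. At $\p$ the corresponding algebra is split for $n$ large (see also Lemma \ref{lem-integral}). As the generic root number is $+1$, these algebras are the localisations of a totally definite quaternion algebra $B\supset E$. Let $\pi'$ be the transfer of $\pi$ to $B^\times$. We identify $B_\p$ with $M_2(K)$ so that $E_\p=K[\vartheta]$, where $\vartheta=\smatr01b0$ and $b\in\cO$.

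Let $\Sigma$ be a sufficiently large finite set of primes containing $\p$. We choose a $\overline\Q$-valued pure tensor $\varphi^0\in\pi'$ as follows:
\begin{enumerate}
\item[--] outside $\Sigma$, it is spherical;
\item[--] at $\mathfrak q\in\Sigma\setminus\{\p\}$ non-split in $E$, it is a $\chi_0^{-1}$-eigenvector of $T(F_{\mathfrak q})$;
\item[--] at $\mathfrak q\in\Sigma\setminus\{\p\}$ split in $E$, we identify $T$ with the diagonal torus and take the function $\chi_0^{-1}1_{\cO_{F_{\mathfrak q}}^\times}$ in the Kirillov model;
\item[--] at $\p$, we take the function $1_{\cO^\times}$ in the Kirillov model relative to $\psi$.
\end{enumerate}
Then $U$ acts on $\varphi^0$ by $\chi_0^{-1}$, and $u(\cO)$ and $a(\cO^\times)$ fix it. Also $\varphi_m^0\neq0$ for all $m$: for $m\geq1$ its Kirillov function at $\p$ is $p^{dm}1_{1+p^m\cO}$. These are the only properties of $\varphi^0$ used in \S\ref{subsec-L}. They are shared by its complex conjugate, with $\chi_0^{-1}$ in place of $\chi_0$. We take $L$ large enough to contain the values of $\chi_0$ and of both forms.

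Put $\eta_B=\eta\circ\Nrd$. Let $V\subset(B\otimes\A_{F,f}^\p)^\times$ be a compact open subgroup fixing $\varphi^0$, on which $\eta_B$ is trivial, and let
\[\cY=B^\times\backslash(B\otimes\A_{F,f})^\times/\A_{F,f}^\times V.\]
For a sign $\delta$, let $\varphi^\delta=\frac12(\varphi^0+\delta\eta_B\varphi^0)$. This is the restriction of $\varphi^0$ to the set where $\eta_B=\delta$, extended by zero. We have $\varphi_m^\delta\neq0$ for all $m$, because $\pi'\cap\eta_B\pi'=0$.

Let $\mathbb T$ be the completed spherical Hecke algebra, away from a large finite set of primes, acting on $C(\cY,\Z_p)$. Let $\Pi\subset C(\cY,\Q_p)$ be the subspace killed by the common annihilator of $\varphi^+$ and $\varphi^-$ in $\mathbb T$.

\begin{proposition}
The representation $\Pi$ satisfies Assumption C.
\end{proposition}

\begin{proof}
After a finite extension of scalars, $\Pi$ is a finite sum of eigenspaces of $\mathbb T$, each containing a non-zero smooth vector. So it suffices to show that every eigenspace has an infinitesimal character.

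We use the following special case of \cite[Thm. 1.1]{DPS}. Let a complete noetherian local ring act on a finitely generated projective module over the Iwasawa algebra of $H$, and let $\zeta$ be a homomorphism from the centre of $U(\mathfrak g)$ to the functions on the rigid generic fibre of this ring. Suppose that, for each irreducible algebraic representation $W$ of $\mathrm{Res}_{K/\Q_p}\PGL_2$, the ring acts semisimply on the $W$-isotypic vectors of the dual Banach space, and that $\zeta$ specialises at each eigensystem found there to the infinitesimal character of $W$. Then every eigenspace has the infinitesimal character obtained by specialising $\zeta$.

The module $\Z_p[[\cY]]$ is finite free over $\Z_p[[H]]$. For $W=\bigotimes_\sigma\mathrm{Sym}^{k_\sigma}\otimes\det^{-k_\sigma/2}$, with all $k_\sigma$ even, the $W$-isotypic vectors are classical forms on $B^\times$, and $\mathbb T$ acts on them semisimply. The $\sigma$-labelled Hodge--Tate weights at $\p$ of the associated Galois representations differ by $k_\sigma+1$. Since the algebraic vectors are dense, these representations glue to a continuous two-dimensional determinant with values in $\mathbb T$, and $\mathbb T$ is a finite product of complete noetherian local rings (\cite{Che}).

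By \cite[Thm. 1.1]{PQ}, the coefficients of the Sen polynomial of a rigid analytic family of determinants are analytic functions. Define $\zeta$ by sending $4\mathcal C_\sigma+1$ to the discriminant of the $\sigma$-labelled Sen polynomial. As $4\mathcal C_\sigma+1$ acts on $W$ by $(k_\sigma+1)^2$, the criterion applies to each local factor of $\mathbb T$.
\end{proof}

The results of Section 2 thus apply to $\varphi^+$ and $\varphi^-$. Our other global ingredient is the following case of \cite[Cor. 2.10]{CV1}. Its hypothesis, that the elements of $\Delta$ be distinct modulo $\p$-rational elements, is Lemma \ref{lem-delta}.

\begin{theorem}\label{thm-CV}
Fix $l\geq1$. For all $g\in G$ outside finitely many double cosets in $T(K)\backslash G/H_l$, the following holds. Let $t_0\in T(\A_{F,f})$, and for each $\sigma\in\Delta$ let $o_\sigma\in\cY/H_l$ have the same reduced norm as $\sigma t_0g$ in
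\[F^\times_{>0}\backslash\A_{F,f}^\times/(\A_{F,f}^\times)^2\Nrd(VH_l).\]
Then there is a $t\in T(\A_{F,f})$ such that $\sigma tg=o_\sigma$ in $\cY/H_l$ for all $\sigma\in\Delta$.
\end{theorem}

\subsection{Toric periods}

For $X\in\cX$ define $\xi_X\in K^\times$ by $X(\exp(x\vartheta))=-\ell(\xi_Xx)$ for small $x\in K$, and put
\[\delta(X,n)=\eta_\p(p^n/\xi_X).\]
Fix $X_0\in\cX$ and write $\xi=\xi_{X_0}$. For $k$ large set
\[g_k=a(p^k/\xi),\qquad t_k(x)=\exp(p^k\xi^{-1}x\vartheta),\qquad T_k=t_k(\cO).\]
For $k$ large, $\chi_0$ is trivial on $T_k$, and $T_k$ is identified with an open subgroup of $\Gamma$. There is an integer $j_1$, independent of $k$, with $T_k\subset\Gamma^{p^{k-j_1}}$. Uniformly for $x$ in a compact subset of $K$, we have
\begin{equation}\label{eq-degenerate}
g_k^{-1}t_k(x)g_k=\exp\smatr0x{bp^{2k}\xi^{-2}x}0\longrightarrow u(x)\qquad(k\to\infty).
\end{equation}

Let $\mathscr U=X_0+p^j\Hom(\cG,\Z_p)$, where $j\geq1$ is so large that $\xi_X\in\xi(1+p\cO)$ and $\eta_\p(\xi_X)=\eta_\p(\xi)$ on $\mathscr U$. For any $g\in G$, the function $t\mapsto\chi_0(t)\varphi^0(tg)$ factors through $\cG$. By \eqref{eq-degenerate}, for $X\in\mathscr U$ and $n$ large we can define
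\[P_n(X)=\sum_{t\in\cG/T_n}\chi_{X,n}(t)\varphi^0(tg_n).\]
In this sum $\varphi^0$ may be replaced by $\varphi^\delta$ with $\delta=\delta(X,n)$, since $\eta_B(tg_n)=\delta$.

\begin{lemma}\label{lem-integral}
Let $\Psi(g)=\langle g\varphi^0,\varphi^0\rangle/\langle\varphi^0,\varphi^0\rangle$ for $g\in G$. For $n$ large and $X\in\mathscr U$,
\[\int_{T(K)}\chi_{X,n}(t)\Psi(g_n^{-1}tg_n)\,dt=\frac{\vol(T_n)}{1-\mathrm N\p^{-1}}.\]
\end{lemma}

\begin{proof}
The function $\Psi$ is bi-invariant under some $H_{l_0}$. Put $m=l_0+2$. By \eqref{eq-degenerate}, the integral over $T_{n-m}$ equals
\[\vol(T_n)\sum_{x\in p^{-m}\cO/\cO}\psi(-x\xi_X/\xi)\Psi(u(x)).\]
In the Kirillov model, the sum is $p^{dm}/[\cO^\times:1+p^m\cO]=(1-\mathrm N\p^{-1})^{-1}$.

It remains to show that the complement contributes zero. Write $t\notin T_{n-m}$ as $\alpha+\beta\vartheta$ with $\min(v(\alpha),v(\beta))=0$, and put $g=g_n^{-1}tg_n$. The first row of $g$ is $(\alpha,\beta')$, where $\beta'=\beta\xi/p^n$ has valuation less than $-m$. For $z\in p^{-1}\cO$, the element $z'=-z\det(t)/\beta'^2$ lies in $p^{l_0}\cO$, and
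\[g^{-1}\bar u(z')g=\begin{pmatrix}1+z\alpha/\beta'&z\\-z\alpha^2/\beta'^2&1-z\alpha/\beta'\end{pmatrix}\in u(z)H_{l_0}.\]
Hence $\Psi(gu(z))=\Psi(g)$. By \eqref{eq-degenerate}, the function $t\mapsto\Psi(g_n^{-1}tg_n)$ is therefore $T_{n-1}$-invariant outside $T_{n-m}$. But $\chi_{X,n}$ is non-trivial on $T_{n-1}$.
\end{proof}

\begin{corollary}\label{cor-wald}
There is a constant $\Omega_0\in\mathbb C^\times$, independent of $X_0$, $X$ and $n$, such that for $\chi=\chi_{X,n}$ with $X\in\mathscr U$ and $n$ large,
\[\mathrm N(\mathfrak f_\chi)\,L^\Sigma(\tfrac12,\pi_E\otimes\chi)=\Omega_0\,P_n(X)\overline{P_n(X)},\]
where $L^\Sigma$ is the $L$-function without its Euler factors at $\Sigma$.
\end{corollary}

\begin{proof}
Waldspurger's formula \cite{Wal} says that the squared absolute value of the toric period of $g_n\varphi^0$ against $\chi$ is a non-zero constant times $L^\Sigma(\frac12,\pi_E\otimes\chi)$ times the product over $\Sigma$ of the local integrals of matrix coefficients. The period is a constant times $\vol(T_n)P_n(X)$. At $\mathfrak q\in\Sigma\setminus\{\p\}$, by the choice of $\varphi^0$, the local integral is the volume of the maximal compact subgroup of $T(F_{\mathfrak q})$. At $\p$ it is given by Lemma \ref{lem-integral}. Finally, $\vol(T_n)$ and $\mathrm N(\mathfrak f_\chi)^{-1}$ are both constant multiples of $|p^n/\xi|_K$.
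\end{proof}

\subsection{The $L$-function in characteristic $p$}\label{subsec-L}

Choose $C$ and an even integer $N$ for which Proposition \ref{prop-size} and Theorem \ref{thm-limit} hold for both $\varphi^+$ and $\varphi^-$. We take $N$ divisible by the degree of the residue field of $\bk$. Fix a class of $n$ modulo $N$. It determines the sign $\delta=\delta(X_0,n)$, and we let $w_m$, $\rho_n$, $\bw_k$ be attached to $\varphi^\delta$ and to this class. Since $\iota_{n+1}=\iota_n^p$ on $\cO_L$, the constant sequence $\chi_0(t)$ has a limit $\bar\chi_0(t)$ along the class, and $\bar\chi_0$ is a character with values in $\cO_\bk^\times$.

Enlarge $j$ so that $p^{j-j_1}\geq pC+2$. Let $\gamma_1,\dots,\gamma_d$ be a basis of $\Gamma$, and define a character $\boldsymbol\kappa:\cG\to\mathcal A_j^\times$, trivial on $\Delta$, by
\[\boldsymbol\kappa(\gamma_i)=\eps^{X_0(\gamma_i)}(1+Z_i).\]
For $X\in\mathscr U$ it specialises to $\eps^X$ at the point $Z_i=\eps^{(X-X_0)(\gamma_i)}-1$. We write $\cL(X)$ for the value of $\cL\in\mathcal A_j$ at this point.

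\begin{theorem}\label{thm-L}
There is a non-zero $\cL\in\mathcal A_j$ such that, as $n\to\infty$ in the chosen class,
\[P_n(X)/\rho_n\rightsquigarrow\cL(X)\]
uniformly for $X\in\mathscr U$.
\end{theorem}

\begin{proof}
Let $l$ be as in the proof of Theorem \ref{thm-limit}. For $k$ large, choose $\Delta$-stable sets $\cR_k$ of representatives of $\cG/T_k$ such that $\cR_{k+1}=\cR_k\cdot t_k(\cS)$. Consider the functions $\phi_k(t)=\bar\chi_0(t)\bw_k(tg_k)$ on $\cG$, and the Riemann sums
\[\cL_k=\sum_{t\in\cR_k}\boldsymbol\kappa(t)\phi_k(t)\in\mathcal A_j.\]

\emph{Convergence.} By \eqref{eq-degenerate} there is a $k_1$ such that, for $k\geq k_1$ and $x\in\cO$,
\begin{equation}\label{eq-cosets}
t_k(x)g_k\in g_ku(x)H_l,\qquad t_k(x)g_{k+1}\in g_ku(x)a(p)H_l.
\end{equation}
Since $T_k\subset\Gamma^{p^{k-j_1}}$, we also have
\[\val\bigl(\boldsymbol\kappa(t_k(x))-\eps^{-p^k\ell(x)}\bigr)\geq p^{j+k-j_1}\geq(pC+2)p^k.\]
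Combining these facts with Theorem \ref{thm-limit}(i)--(iii), we get for all $t\in\cG$ and $k\geq k_1$
\begin{equation}\label{eq-dist}
\val\Bigl(\sum_{x\in\cS}(\boldsymbol\kappa\phi_{k+1})(t\,t_k(x))-(\boldsymbol\kappa\phi_k)(t)\Bigr)\geq2p^k.
\end{equation}
So the $\cL_k$ converge to some $\cL\in\mathcal A_j$.

\emph{Interpolation.} For $k_1\leq k\leq n$ put
\[\cL_{n,k}(X)=\rho_n^{-1}\sum_{t\in\cR_k}\chi_{X,n}(t)w_{n-k}(tg_k).\]
We repeat the last computation in characteristic zero. The function $w_{n-k-1}/\rho_n$ has valuation at least $-Cp^{k+1}\theta_n$ by Proposition \ref{prop-size}. It is $H_l$-invariant up to an error of valuation at least $2p^{k+1}\theta_n$ by Corollary \ref{cor-level}. The difference between $\chi_{X,n}(t_k(x))$ and $\psi(-x/p^{n-k})$ has valuation at least $(pC+2)p^k\theta_n$. Hence \eqref{eq-rec} and \eqref{eq-cosets} give
\[v\bigl(\cL_{n,k+1}(X)-\cL_{n,k}(X)\bigr)\geq2p^k\theta_n\qquad(k_1\leq k<n).\]
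As $\cL_{n,n}(X)=P_n(X)/\rho_n$, we obtain $v(P_n(X)/\rho_n-\cL_{n,k}(X))\geq2p^k\theta_n$. For fixed $k$ the sum $\cL_{n,k}(X)$ has a fixed finite number of terms, and $\cL_{n,k}(X)\rightsquigarrow\cL_k(X)$ uniformly in $X$. Letting $k$ grow proves the interpolation property.

\emph{Non-vanishing.} Suppose that $\cL=0$. For each $s\geq0$, the continuous homomorphism
\[\mathcal A_j\to\bk[Z_1,\dots,Z_d]/(Z_1^{p^s},\dots,Z_d^{p^s})=\bk[\Gamma/\Gamma^{p^s}]\]
sends $\boldsymbol\kappa(t)$ to $\eps^{X_0(t)}[t]$. It follows that, for every compact open $\Delta$-stable subset $\mathcal W$ of $\cG$,
\[\lim_{k'\to\infty}\sum_{t\in\cR_{k'}\cap\mathcal W}\eps^{X_0(t)}\phi_{k'}(t)=0.\]
Take $\mathcal W=\Delta tT_k$ with $t\in\cR_k$ and $k\geq k_1$, and sum the estimates \eqref{eq-dist} at $Z=0$. We find
\begin{equation}\label{eq-small}
\val\Bigl(\sum_{\sigma\in\Delta}\bar\chi_0(\sigma)\bw_k(\sigma tg_k)\Bigr)\geq2p^k.
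\end{equation}
By \eqref{eq-cosets} and Theorem \ref{thm-limit}(ii), (iii), multiplying $t$ by an element of $T_k$ multiplies this sum by a unit, up to an error of valuation at least $2p^k$. So \eqref{eq-small} holds for all $t\in T(\A_{F,f})$.

The conductor of the order $E_\p\cap g_kM_2(\cO)g_k^{-1}$ tends to infinity with $k$. We may therefore fix $k$ so large that Theorem \ref{thm-CV} applies to $g_k$. Choose $o\in\cY$ with $\val\bw_k(o)\leq0$. As $\varphi^\delta$ is supported where $\eta_B=\eta_B(g_n)$, we have $\eta_B(o)=\eta_B(g_k)$. By class field theory, there is a $t_0$ such that $t_0g_k$ and $o$ have the same reduced norm.

Apply Theorem \ref{thm-CV} twice, with $o_\sigma=\sigma t_0g_k$ for $\sigma\neq1$, and with $o_1=o$ and $o_1=o\,u(\beta_1)$ respectively. Subtracting the two resulting instances of \eqref{eq-small} and using Theorem \ref{thm-limit}(ii), (iii), we get
\[\val\bigl((\eps^{p^k}-1)\bw_k(o)\bigr)\geq2p^k.\]
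The left hand side is at most $p^k$, which is a contradiction.
\end{proof}

\subsection{Consequences}

We first determine the valuations of the periods, and then those of the $L$-values.

\begin{corollary}\label{cor-period}
For $X\in\mathscr U$ outside a finite union of linear hyperplanes, and for $n$ large,
\[v(P_n(X))=\mu_{\varphi^{\delta(X,n)}}+\lambda'(X,n)/p^n,\]
where $\lambda'(X,n)\in\Q$ is locally constant in $X$ and depends on $n$ only modulo $N$.
\end{corollary}

\begin{proof}
Fix a class modulo $N$, and let $\cL$ be given by Theorem \ref{thm-L}. If $\cL(X)\neq0$, then
\[v(P_n(X))=v(\rho_n)+\theta_n\val\cL(X)\]
for large $n$ in the class. By Theorem \ref{thm-limit}, this has the required form.

By Lemma \ref{lem-zeros}, the set $\mathcal Z=\{X\in\mathscr U:\cL(X)=0\}$ lies in a finite union of affine hyperplanes. It is the set of $X$ for which $v(P_n(X)/\rho_n)/\theta_n\to\infty$. If $s\in1+p^j\Z_p$ is a value of the cyclotomic character of $\Gal(\bQp/L)$, then $P_n(sX)$ is a Galois conjugate of $P_n(X)$. So $\mathcal Z$ is stable under an open subgroup of $\Z_p^\times$. For $X\in\mathcal Z$, one of the affine hyperplanes thus contains two distinct multiples of $X$, and hence contains both $X$ and $0$. The hyperplanes which do not pass through $0$ can therefore be discarded.
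\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The compact set $\cX$ is covered by finitely many sets $\mathscr U$. The complex conjugate $\overline{P_n(X)}$ is the period attached to $\overline{\varphi^0}$, $\chi_0^{-1}$ and $-X$. Applying Corollary \ref{cor-period} to both periods, and enlarging $N$, we obtain a formula of the required shape for $v(P_n(X)\overline{P_n(X)})$. Its constant term depends only on $\delta(X,n)$, because $\delta(-X,n)=\eta_\p(-1)\delta(X,n)$.

We conclude with Corollary \ref{cor-wald}, after restoring the Euler factors at $\Sigma$. The factor at $\p$ is $1$ for $n$ large. At a non-split $\mathfrak q\neq\p$ it is a non-zero algebraic constant. At a split $\mathfrak q\neq\p$ its inverse is $Q_{\mathfrak q}(\zeta_{p^n}^{X(t_{\mathfrak q})})$, where $Q_{\mathfrak q}$ is a fixed non-zero Laurent polynomial over $\overline\Q$ and $t_{\mathfrak q}\in T(F_{\mathfrak q})\cong F_{\mathfrak q}^\times$ is a uniformiser. By Lemma \ref{lem-delta}, the equation $X(t_{\mathfrak q})=0$ defines a hyperplane. Outside it, the Weierstrass preparation theorem shows that this inverse has valuation $\mu_{\mathfrak q}+\lambda_{\mathfrak q}(X)/p^n$ for $n$ large, with $\mu_{\mathfrak q}$ independent of $X$ and $\lambda_{\mathfrak q}$ locally constant.

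Since some of the $L$-values are non-zero, $\Omega_0/\Omega$ is algebraic, and it only shifts $\mu^+$ and $\mu^-$. Finally, if $\p$ splits in $E$ then $\eta_\p=1$, so $\delta(X,n)=+$.
\end{proof}

\end{document}
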